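\documentclass[a4paper, 12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{definition}{Definition}

\title{The positivity threshold for plethysm coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05E10, 20C30, 13A50}
\keywords{Plethysm, Foulkes character, invariants of forms, symmetric group,
contour integral}

\begin{document}

\begin{abstract}
We study the multiplicity of $s_\lambda$ in the plethysm $s_\mu[s_\nu]$, where
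$\mu \vdash a$ and $\nu \vdash b$. Let $w$ denote the larger of the number of
rows and the number of columns of a diagram. We show that the multiplicity is
positive, and is given by a convergent expansion, once
$w(\lambda)w(\nu)w(\mu)^{1/b} \leq \delta ab$. This is best possible apart from
the absolute constant $\delta$. As a consequence, for odd $b \geq 3$ the least
degree of an invariant of forms of degree $b$ in a large number $d$ of variables
has order $d^{b/(b-1)}$. The proof rests on a direct estimation of Frobenius'
contour integral.
\end{abstract}

\maketitle

\section{Introduction}

An old problem in representation theory asks for the decomposition of the
composite of two Schur functors. Given partitions $\mu \vdash a$, $\nu \vdash b$
and $\lambda \vdash n = ab$, the \emph{plethysm coefficient}
\[
 p(\lambda;\mu,\nu) = \langle s_\mu[s_\nu], s_\lambda\rangle
\]
is the multiplicity of $S_\lambda V$ in $S_\mu(S_\nu V)$ for $\dim V \geq n$.
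Write $\chi^\lambda$ for the irreducible character of $S_n$ indexed by $\lambda$,
and $f^\lambda$ for its degree. The plethysm $s_\mu[s_\nu]$ corresponds to the
character of $S_n$ induced from an irreducible character $\psi$ of
$G = S_b \wr S_a$, of degree $f^\mu (f^\nu)^a$. If the restriction of
$\chi^\lambda$ to $G$ were proportional to the regular character, the coefficient
would equal
\[
 M = \frac{f^\lambda f^\mu (f^\nu)^a}{a!\,(b!)^a}.
\]

No combinatorial rule for these numbers is known \cite[Problem 9]{stanley}, and
deciding whether they vanish is NP-hard, even with $b$ fixed
\cite{fischer_ikenmeyer}. One can still ask for a threshold. Define the
\emph{width} of a diagram to be $w(\lambda) = \max(\lambda_1, \lambda_1')$. We
consider the following form of the positivity problem.

\begin{problem}\label{main_problem}
Given $\mu$ and $\nu$, how small must $w(\lambda)$ be in order to force
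$p(\lambda;\mu,\nu) > 0$? In this range, how does $p(\lambda;\mu,\nu)$ compare
with $M$?
\end{problem}

Most attention has gone to the Foulkes case $\Sym^a(\Sym^b V)$. Positivity is
known there for special families, such as partitions with even parts \cite{bci}
and certain partitions with a very long first row \cite{bip}. The extremal
constituents of a general plethysm were found in \cite{paget_wildon}. The
asymptotic results of \cite{fulger_zhou} and \cite{kahle_michalek} keep $a$
fixed, so that $\lambda$ has boundedly many rows. We know of no earlier result
which, for even one value of $b \geq 3$, gives positivity for all diagrams of
width $O(\sqrt{n})$.

For such diagrams there are now essentially optimal character bounds, due to
F\'eray and \'Sniady \cite{feray_sniady} for short permutations and to Teyssier
\cite{teyssier} for all permutations. These bound a plethysm coefficient from
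above. They do not show that it is non-zero, because the character sum may be
exponentially smaller than its largest terms. The closest work on structure
constants that we know is that of Slonim \cite{slonim}, who obtains asymptotics
for Kronecker coefficients of three characters of nearly maximal degree, of three
staircases and of three squares.

Here we answer Problem \ref{main_problem} up to an absolute constant, uniformly
in $a$ and $b$. For $\sigma \in S_n$ let $|\sigma|$ be $n$ minus the number of
cycles of $\sigma$. Put
\begin{equation}\label{def_R}
 R(u) = \sum_{h \in G} \frac{\chi^\lambda(h)}{f^\lambda}
 \frac{\psi(h)}{\psi(1)} u^{|h|}, \qquad
 \log R(u) = \sum_{j \geq 1} \gamma_j u^j,
\end{equation}
so that $p(\lambda;\mu,\nu) = M R(1)$.

\begin{theorem}\label{main_theorem}
There is an absolute constant $C$ with the following property. Let
$\mu \vdash a$, $\nu \vdash b$, $\lambda \vdash n = ab$, and set
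\[
 x = \frac{w(\lambda)\, w(\nu)\, w(\mu)^{1/b}}{n}.
\]
\begin{enumerate}
\item[a.] We have $|\gamma_j| \leq n (Cx)^j$ for every $j \geq 1$. If $Cx < 1$
then
\[
 p(\lambda;\mu,\nu) = M \exp\Bigl(\sum_{j \geq 1} \gamma_j\Bigr) > 0.
\]
\item[b.] Suppose that $b \geq 2$, that $\nu$ is a rectangle, and that either $b$
is odd or $\mu_1' \geq \mu_1$. If $w(\nu)w(\mu)^{1/b} \leq \sqrt{n}$, then there
is a $\lambda \vdash n$ with $x \leq 24$ and $p(\lambda;\mu,\nu) = 0$.
\end{enumerate}
\end{theorem}

\begin{rem}
The last hypothesis in part b.\ is harmless: if it fails then $x > 1$ for every
$\lambda$. The term $\gamma_j$ involves only those $h$ with $|h| \leq j$. For
instance, if $b \geq 2$ and $\kappa$ denotes the sum of the contents of a
diagram, then $\gamma_1 = a\,\kappa(\lambda)\kappa(\nu)/\binom{n}{2}$. When
$x \leq n^{-\epsilon}$, the first $\lceil 1/\epsilon \rceil$ terms give an
asymptotic formula.
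\end{rem}

We record three consequences. In them $\delta > 0$ and $K$ are absolute
constants.

\begin{corollary}\label{foulkes_corollary}
The plethysm $h_a[h_b]$ contains $s_\lambda$ for every $\lambda \vdash n = ab$
with $w(\lambda) \leq \delta a^{1-1/b}$. As $n \to \infty$, the proportion of
partitions of $n$ which occur in it tends to $1$ if
$3 \leq b \leq \delta \sqrt{n}/\log n$, and tends to $0$ if
$b \geq 3\sqrt{n}/\log n$. If $b \geq 5$ is fixed and $\lambda$ is a square, then
\[
 \langle h_a[h_b], s_\lambda \rangle \sim e^{-(b-1)(b-5)/12}
 \frac{f^\lambda}{a!\,(b!)^a}.
\]
\end{corollary}

The second consequence concerns the $\SL_d$-invariants of forms of degree $b$ in
$d \geq 2$ variables. An invariant of degree $a$ can exist only if $d \mid ab$.
The least positive degree of an invariant equals $d$ when $b$ is even, and
exceeds $d$ when $b$ is odd \cite{howe}. It is studied by B\"urgisser and
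Ikenmeyer \cite{buergisser_ikenmeyer} under the name of generic minimal degree.
To our knowledge its order of growth for odd $b$ was not known, even for cubic
forms.

\begin{corollary}\label{invariant_corollary}
Let $b \geq 3$ and $d \geq Kb$. There is a non-zero invariant of every degree
$a \geq K d^{b/(b-1)}$ with $d \mid ab$. If $b$ is odd, there is none of positive
degree less than $(d/e)^{b/(b-1)}$.
\end{corollary}

The third concerns Thrall's problem \cite{thrall} of decomposing the higher Lie
characters $L_\rho = \prod_i h_{m_i}[\Lie_i]$, where $\rho \vdash n$ has $m_i$
parts equal to $i$. See \cite{klyachko} and \cite{swanson} for $\rho = (n)$, and
\cite{art} for asymptotic results which hold in probability. Let
$z_\rho = \prod_i i^{m_i} m_i!$.

\begin{corollary}\label{thrall_corollary}
If $y = w(\lambda)\max_i m_i^{1/i} \leq \delta n$, then
$\langle L_\rho, s_\lambda\rangle = e^{O(y)} f^\lambda/z_\rho$. In particular
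$s_\lambda$ occurs in $L_\rho$.
\end{corollary}

Our starting point is an idea of Hough \cite{hough}. Frobenius wrote the
character ratio at a cycle as a contour integral of a rational function. Hough
observed that the individual residues of this function behave erratically, while
the integral around a whole clump of poles is easy to estimate, provided that the
contour keeps its distance from them. He also pointed out that the method meets
an obstacle at permutations with many short cycles, since each cycle costs one
integration. These are exactly the permutations which matter in $S_b \wr S_a$.

We get around the obstacle in two steps. First, we sum over all cycle types, and
apply the contour integral to the \emph{quotient} of the generating functions of
two diagrams which differ by one box. All poles of Frobenius' function are
treated as a single clump, and successive contours are spaced so that the poles
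created along the way contribute a bounded factor. This controls about
$w(\lambda)$ Taylor coefficients. Second, the Jacobi--Trudi determinant turns
this finite amount of information into the non-vanishing of $s_\lambda$ on a
polydisc in the power sum variables. Non-vanishing on a polydisc passes to
plethysms. It also forces the Hall inner product of two symmetric functions to be
non-zero, much as in Grace's apolarity theorem for polynomials in one variable.

Other ideas enter as well. Rattan and \'Sniady \cite{rattan_sniady} bounded
characters through the expansion of Frobenius' integrand at infinity. The use of
cumulants of characters comes from Biane \cite{biane} and \'Sniady \cite{sniady}.
Expanding the logarithm of a polynomial in a zero-free disc is a standard device
in statistical mechanics, see \cite{barvinok}.

We make no attempt to optimize the constants, which are very large. Our results
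do not give a combinatorial rule. They also say nothing about Foulkes'
conjecture, whose non-trivial cases concern diagrams beyond the threshold.

Throughout, $z^{\underline{k}} = z(z-1)\cdots(z-k+1)$, and $\ell(\rho)$ is the
number of parts of $\rho$. Standard facts about symmetric functions are taken
from \cite{macdonald}.

\section{Character theory and plethysm}\label{reduction_section}

A real homogeneous symmetric function of degree $n$ can be written as
\[
 A = \frac{1}{n!}\sum_{\sigma \in S_n} \varphi_A(\sigma) p_\sigma
\]
with $\varphi_A$ a class function. We always assume that $d(A) = \varphi_A(1)$ is
positive, and set $\hat\varphi_A = \varphi_A/d(A)$. Let $t_2, t_3, \ldots$ be
variables, let $t_1 = 1$, and let $t^\sigma$ be the product of $t_k$ over the
cycle lengths $k$ of $\sigma$. Define
\[
 Z_A(t) = \sum_{\sigma \in S_n} \hat\varphi_A(\sigma) t^\sigma .
\]
Then $Z_A(0) = 1$, and
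\begin{equation}\label{homogeneity}
 A = \frac{d(A)}{n!}\, p_1^n\,
 Z_A\Bigl(\frac{p_2}{p_1^2}, \frac{p_3}{p_1^3}, \ldots\Bigr).
\end{equation}

\begin{definition}
For $W > 0$ let $\cD(W) = \{t : |t_k| \leq W^{1-k} \text{ for all } k \geq 2\}$.
We say that $A$ is \emph{$W$-admissible} if $Z_A$ has no zero in $\cD(W)$.
\end{definition}

Since $Z_{AB} = Z_A Z_B$, a product of $W$-admissible functions is
$W$-admissible. If $A$ and $B$ both have degree $n$, then
\begin{equation}\label{pairing}
 \langle A, B\rangle = \frac{d(A)d(B)}{n!} R_{A,B}(1), \qquad
 R_{A,B}(u) = \sum_{\sigma \in S_n}
 \hat\varphi_A(\sigma)\hat\varphi_B(\sigma) u^{|\sigma|}.
\end{equation}

The proof of Theorem \ref{main_theorem} depends on two propositions.

\begin{proposition}\label{schur_prop}
There is an absolute constant $C_1 \geq 1$ such that every Schur function
$s_\lambda$ is $C_1 w(\lambda)$-admissible.
\end{proposition}

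\begin{proposition}\label{pairing_prop}
There is an absolute constant $C_2$ with the following property. If $A$ and $B$
have degree $n$ and are $\alpha$-admissible and $\beta$-admissible respectively,
then $R_{A,B}(u) \neq 0$ for $|u| \leq n/(C_2 \alpha\beta)$.
\end{proposition}

We first draw some consequences of admissibility. By a \emph{type} we mean a
partition $\rho$ with all parts at least $2$. We put
$j(\rho) = |\rho| - \ell(\rho)$ and $t_\rho = \prod_i t_{\rho_i}$. Note that
\begin{equation}\label{type_bounds}
 \ell(\rho) \leq j(\rho), \qquad |\rho| \leq 2j(\rho), \qquad
 \prod_i \rho_i \leq 2^{j(\rho)}.
\end{equation}
There are $n^{\underline{|\rho|}}/z_\rho$ permutations in $S_n$ whose non-trivial
cycles have the lengths $\rho$, and each has $|\sigma| = j(\rho)$.

\begin{lemma}\label{basic_lemma}
Let $A$ have degree $n$ and be $W$-admissible.
\begin{enumerate}
\item[a.] On $\cD(2W)$ we have $2^{-n} \leq |Z_A| \leq (3/2)^n$.
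\item[b.] The coefficient of $t_\rho$ in $\log Z_A$ has modulus at most
$nW^{j(\rho)}$.
\item[c.] For all $\sigma \in S_n$ we have
$|\hat\varphi_A(\sigma)| \leq (4e^3 W/n)^{|\sigma|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\tau \in \cD(W)$ and put $t_k = u^{k-1}\tau_k$. Then $Z_A$ becomes a
polynomial in $u$ of degree less than $n$, with no zero in $|u| \leq 1$. It
therefore equals $\prod_i (1-\zeta_i u)$ with all $|\zeta_i| < 1$. Taking
$u = \frac12$ gives a. The coefficient of $u^j$ in the logarithm has modulus at
most $n$ for every $\tau \in \cD(W)$, so Cauchy's inequality in $\tau$ gives b.

For c., let $\sigma \neq 1$ have type $\rho$, with $m_k$ parts equal to $k$, and
write $\ell = \ell(\rho)$, $j = j(\rho)$. In the variables $y_k = W^{k-1}t_k$,
part b.\ shows that $Z_A$ is majorized coefficientwise by
$\exp(n(\prod_k (1-y_k)^{-1} - 1))$. At the point $y_k = m_k/2n$ this majorant is
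at most $e^{\ell}$. Hence the coefficient of $y_\rho$ in $Z_A$ has modulus at
most
\[
 e^\ell \prod_{k} \Bigl(\frac{2n}{m_k}\Bigr)^{m_k}
 \leq \frac{(2en)^\ell}{\prod_k m_k!}.
\]
This coefficient equals
$W^{-j}\hat\varphi_A(\sigma) n^{\underline{|\rho|}}/z_\rho$. By
(\ref{type_bounds}) and $n^{\underline{m}} \geq (n/e)^m$,
\[
 |\hat\varphi_A(\sigma)| \leq (2W)^j (2en)^\ell (e/n)^{j+\ell}
 \leq (4e^3W/n)^j. \qedhere
\]
\end{proof}

For $A = s_\lambda$, part c.\ is an estimate of the kind proved in
\cite{feray_sniady} and \cite{teyssier}. We use it only as a tool. The next lemma
is the source of the exponent $1/b$.

\begin{lemma}\label{plethysm_lemma}
Let $A$ have degree $a$ and be $\alpha$-admissible. Let $B$ have degree $b$ and
be $\beta$-admissible, and set $H = b!/d(B)$. Then $A[B]$ is $W$-admissible for
\[
 W = \max\bigl(2\beta,\; 6(\alpha H)^{1/b}\bigr),
\]
and $d(A[B]) = (ab)!\,d(A)/(a!\,H^a)$.
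\end{lemma}

\begin{proof}
Set $p_k = t_k$ for all $k \geq 1$. Then $p_m[B] = Y_m/H$, where
\[
 Y_m = \sum_{\sigma \in S_b} \hat\varphi_B(\sigma) \prod_{k} t_{mk}
\]
and the product is over the cycle lengths $k$ of $\sigma$. In particular
$Y_1 = Z_B$. By (\ref{homogeneity}), wherever $Y_1 \neq 0$ we have
\begin{equation}\label{composition}
 A[B] = \frac{d(A)}{a!\,H^a}\, Y_1^a\, Z_A(T_2, T_3, \ldots), \qquad
 T_m = \frac{H^{m-1} Y_m}{Y_1^m}.
\end{equation}
Taking $t = 0$ gives the formula for $d(A[B])$.

On $\cD(W)$, Lemma \ref{basic_lemma} gives $|Y_1| \geq 2^{-b}$. For $m \geq 2$,
the polynomial $Y_m$ attains its maximum modulus over $\cD(W)$ on the torus
$|t_k| = W^{1-k}$. On this torus
\[
 Y_m = t_m^b\, Z_B\Bigl(\frac{t_{2m}}{t_m^2}, \frac{t_{3m}}{t_m^3},
 \ldots\Bigr), \qquad \Bigl|\frac{t_{km}}{t_m^k}\Bigr| = W^{1-k}.
\]
Thus $|Y_m| \leq (3/2)^b W^{-(m-1)b}$ throughout $\cD(W)$. Since
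$\frac32 \cdot 2^m \leq 6^{m-1}$, it follows that
\[
 |T_m| \leq \bigl(H (6/W)^b\bigr)^{m-1} \leq \alpha^{1-m}.
\]
So $T \in \cD(\alpha)$, and (\ref{composition}) does not vanish.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{main_theorem} part a.]
The number $H_\nu = b!/f^\nu$ is the product of the hook lengths of $\nu$, so
$H_\nu \leq (2w(\nu))^b$. By Proposition \ref{schur_prop} and Lemma
\ref{plethysm_lemma}, the function $B = s_\mu[s_\nu]$ is
$12C_1 w(\nu)w(\mu)^{1/b}$-admissible. Take $A = s_\lambda$. Frobenius
reciprocity shows that $R_{A,B}$ is the polynomial $R$ of (\ref{def_R}).

By Proposition \ref{pairing_prop}, $R$ has no zero in $|u| \leq 1/(Cx)$, where
$C = 12C_1^2C_2$. Its degree is less than $n$, so $R(u) = \prod_i (1-\zeta_i u)$
with fewer than $n$ factors and all $|\zeta_i| \leq Cx$. Hence
$\gamma_j = -\frac1j\sum_i \zeta_i^j$ satisfies the stated bound. If $Cx < 1$
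then the series for $\log R$ converges at $u = 1$, and its coefficients are real.
\end{proof}

Proposition \ref{schur_prop} is proved in Section \ref{schur_section}, from a
contour estimate which is stated in the next section. Proposition
\ref{pairing_prop} is proved in Section \ref{pairing_section}. Part b.\ of
Theorem \ref{main_theorem} and the corollaries are left to the appendices.

\section{Character theory of $S_n$}

Write $Z_\lambda$ for $Z_{s_\lambda}$, with $Z_\emptyset = 1$, and put
$H_\lambda = |\lambda|!/f^\lambda$. The box in row $i$ and column $j$ has content
$c = j - i$. A box which can be added to a diagram, or removed from it, is
determined by its content. We write $\lambda + \xi$ and $\lambda - c$ for the
resulting diagrams.

In Frobenius notation $\lambda = (a_1, \ldots, a_m | b_1, \ldots, b_m)$, with
half-integer coordinates, let
\[
 F_\lambda(z) = z \prod_{j=1}^m \frac{z - a_j - \frac12}{z - a_j + \frac12}
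 \cdot \frac{z + b_j + \frac12}{z + b_j - \frac12}.
\]
This is the case $k = 1$ of the integrand $F_k^{a,b}$ in Frobenius' formula, as
written in \cite{hough}. Telescoping along each diagonal hook gives
\begin{equation}\label{F_product}
 F_\lambda(z) = z \prod_{\square \in \lambda}
 \Bigl(1 - \frac{1}{(z - c(\square))^2}\Bigr).
\end{equation}
We use two standard properties of this function, see \cite{kerov}. Its zeros are
the contents of the boxes which can be added to $\lambda$. Its partial fraction
expansion is
\begin{equation}\label{F_poles}
 F_\lambda(z) = z - \sum_{c} \frac{H_\lambda/H_{\lambda - c}}{z - c}, \qquad
 \sum_c \frac{H_\lambda}{H_{\lambda-c}} = |\lambda|,
\end{equation}
where $c$ runs over the contents of the removable boxes.

The next lemma describes the effect on $Z_\lambda$ of adding a box. It is a
variant of the Murnaghan--Nakayama rule with a marked cycle, compare
\cite{strahov}.

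\begin{lemma}\label{branching_lemma}
Let $c_0 = \xi$ be the content of a box which can be added to $\lambda$. Then
\begin{equation}\label{branching}
 Z_{\lambda + \xi} = \sum_{k \geq 1} t_k
 \sum_{\lambda = \lambda^0 \supset \cdots \supset \lambda^{k-1}}
 \frac{H_\lambda}{H_{\lambda^{k-1}}}\,
 \frac{Z_{\lambda^{k-1}}}{\prod_{i=1}^{k-1}(c_{i-1} - c_i)},
\end{equation}
where the inner sum is over chains with $\lambda^i = \lambda^{i-1} - c_i$.
\end{lemma}

\begin{proof}
Let $n = |\lambda|$. The central element
$\Omega_m = \sum_{\sigma \in S_m} t^\sigma \sigma$ acts as the scalar $Z_\kappa$
on the irreducible module $V_\kappa$ of $S_m$. Group the terms of $\Omega_{n+1}$
according to the cycle through $n+1$. There are $n^{\underline{k-1}}$ such cycles
of length $k$, and each contributes an $S_n$-conjugate of
\[
 t_k\, \pi_k\, \Omega_{n+1-k}, \qquad
 \pi_k = (n, n+1)(n-1, n)\cdots(n-k+2, n-k+3).
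\]
Let $\Pi$ be the projection of $V_{\lambda+\xi}$ onto its $S_n$-submodule
$V_\lambda$. It commutes with $S_n$, so
\[
 f^\lambda Z_{\lambda+\xi} = \sum_{k \geq 1} t_k\, n^{\underline{k-1}}
 \operatorname{tr}(\Pi\, \pi_k\, \Omega_{n+1-k}).
\]

We compute the trace in Young's orthogonal basis $(e_T)$, see
\cite{okounkov_vershik}. Let $c(i)$ be the content of the entry $i$ of $T$. The
transposition $(i,i+1)$ sends $e_T$ to $e_T/(c(i+1) - c(i))$ plus a multiple of
$e_{(i,i+1)T}$. No non-empty subproduct of $\pi_k$ is the identity. Hence the
diagonal entry of $\pi_k$ at $T$ is $\prod_i (c(i+1) - c(i))^{-1}$, the product
being over $n-k+2 \leq i \leq n$.

The tableaux in the range of $\Pi$ have $n+1$ in the new box. The positions of
$n, \ldots, n-k+2$ determine a chain as in the statement. Each chain arises from
$f^{\lambda^{k-1}}$ tableaux, on which $\Omega_{n+1-k}$ acts as
$Z_{\lambda^{k-1}}$. Finally,
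$n^{\underline{k-1}} f^{\lambda^{k-1}}/f^\lambda = H_\lambda/H_{\lambda^{k-1}}$.
\end{proof}

We can now state the contour estimate. Fix an integer $L \geq 1$ and complex
numbers $\tau_k$ with $\tau_1 = 1$ and $|\tau_k| \leq 1$. Substitute
\begin{equation}\label{substitution}
 t_k = \tau_k (\epsilon v)^{k-1}, \qquad \epsilon = \frac{1}{48L},
\end{equation}
so that each $Z_\kappa$ becomes a polynomial in $v$ with constant term $1$. For a
formal power series $g = \sum g_j v^j$ put
\[
 \|g\| = \sum_{j \leq L} |g_j|.
\]
This seminorm is submultiplicative.

\begin{theorem}\label{quotient_theorem}
If $\lambda + \xi$ has at most $L$ rows and at most $L$ columns, then
\[
 \Bigl\| \frac{Z_{\lambda+\xi}}{Z_\lambda} - 1 \Bigr\| \leq \frac13.
\]
Consequently $Z_{\lambda+\xi}/Z_\lambda$ and its reciprocal both have seminorm at
most $\frac32$.
\end{theorem}

\section{Proof of Theorem \ref{quotient_theorem}}

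For a diagram $\kappa$ and an addable content $\xi$, put
$Y(\kappa,\xi) = Z_{\kappa+\xi}/Z_\kappa$. Let $U_k(\kappa,\xi)$ be the $k$th
inner sum in (\ref{branching}), formed for $\kappa$ and multiplied by
$(\epsilon v)^{k-1}/Z_\kappa$. Then $U_1 = 1$ and $Y = \sum_k \tau_k U_k$.
Separating the first step of a chain gives
\begin{equation}\label{residue_recursion}
 U_{k+1}(\kappa,\xi) = \epsilon v \sum_c
 \frac{H_\kappa/H_{\kappa-c}}{\xi - c}\,
 \frac{U_k(\kappa - c, c)}{Y(\kappa - c, c)}.
\end{equation}

The terms of this sum have both signs, and the denominators may be as small as
$1$. Taking absolute values would already lose a factor $\log L$ for the
staircase. By (\ref{F_poles}), however, the sum is a sum of residues of
$F_\kappa$, and we follow \cite{hough} in estimating the integral instead. For
this purpose we must allow boxes to be removed at complex positions.

Fix $\lambda$ as in the theorem. For $r \geq 0$ put
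\[
 F^{(r)}(z) = F_\lambda(z) \prod_{i=1}^r
 \Bigl(1 - \frac{1}{(z - z_i)^2}\Bigr)^{-1}.
\]
We define power series $U_k^{(r)}$ and $Y^{(r)}$ in $v$, whose coefficients are
polynomials in $z_1, \ldots, z_r$ and $\xi$. Set $U_1^{(r)} = 1$,
$Y^{(r)} = \sum_k \tau_k U_k^{(r)}$, and
\begin{equation}\label{contour_recursion}
 U_{k+1}^{(r)}(z_1, \ldots, z_r; \xi) = \frac{\epsilon v}{2\pi i} \oint
 F^{(r)}(z)\, \frac{U_k^{(r+1)}}{Y^{(r+1)}}(z_1, \ldots, z_r, z; z)\,
 \frac{dz}{z - \xi}.
\end{equation}
The integral is taken coefficientwise, over a circle which encloses $\xi$ and all
poles of $F^{(r)}$. Equivalently, one expands the product in front of
$dz/(z-\xi)$ at $z = \infty$, keeps the non-negative powers of $z$, and replaces
$z$ by $\xi$. The result is again a polynomial. Because of the factor $v$, the
recursion determines the coefficient of $v^j$ from coefficients of lower order.
It also shows that $U_k^{(r)}$ is divisible by $v^{k-1}$.

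\begin{lemma}\label{agreement_lemma}
Let $\kappa$ be obtained from $\lambda$ by successively removing boxes of
contents $c_1, \ldots, c_r$, and let $\xi$ be an addable content of $\kappa$.
Then
\[
 U_k^{(r)}(c_1, \ldots, c_r; \xi) = U_k(\kappa,\xi).
\]
\end{lemma}

\begin{proof}
We induct on the power of $v$, for all $r$ and $k$ at once. By (\ref{F_product}),
the substitution $z_i = c_i$ turns $F^{(r)}$ into $F_\kappa$. Since
$F_\kappa(\xi) = 0$, the integrand in (\ref{contour_recursion}) has no pole at
$\xi$. Its only poles are the removable contents $c$ of $\kappa$. Each such $c$
is an addable content of $\kappa - c$, so the inductive hypothesis applies at
$z = c$. By (\ref{F_poles}), the residue theorem now gives
(\ref{residue_recursion}).
\end{proof}

We place the successive contours on the circles of radii
\[
 \varrho_i = 2L + 2i, \qquad i = 1, 2, \ldots.
\]
Consider a Laurent series in $z_1, \ldots, z_r$ and one further variable, which
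will be $z$ or $\xi$. Let $|\cdot|_r$ denote the sum of the moduli of its terms
when $|z_i| = \varrho_i$ and the last variable has modulus $\varrho_{r+1}$. This
norm is submultiplicative, and discarding terms does not increase it. For a
polynomial $P(z_1, \ldots, z_{r+1}; \xi)$ we also have
\begin{equation}\label{diagonal}
 |P(z_1, \ldots, z_r, z; z)|_r \leq |P|_{r+1},
\end{equation}
because $\varrho_{r+1} \leq \varrho_{r+2}$.

\begin{lemma}\label{integrand_lemma}
For $0 \leq r < L$, the expansion of $F^{(r)}$ at $z = \infty$ satisfies
$|F^{(r)}|_r \leq 8L$.
\end{lemma}

\begin{proof}
We have $2L \leq \varrho_{r+1} \leq 4L$. The contents of $\lambda$ have modulus
less than $L$, and $|\lambda| \leq L^2$. So (\ref{F_poles}) gives
\[
 |F_\lambda|_r \leq \varrho_{r+1} + \frac{L^2}{\varrho_{r+1} - L} \leq 5L.
\]
Next, $|(z - z_i)^{-1}|_r = (\varrho_{r+1} - \varrho_i)^{-1} = (2(r+1-i))^{-1}$.
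The remaining factors of $F^{(r)}$ therefore contribute at most
\[
 \prod_{m \geq 1} \Bigl(1 - \frac{1}{4m^2}\Bigr)^{-1} = \frac{\pi}{2},
\]
and $5\pi/2 < 8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quotient_theorem}]
For $0 \leq r \leq L$ let
\[
 N_r = \sum_{k \geq 2} \sum_{j \leq L - r} \bigl|[v^j]\, U_k^{(r)}\bigr|_r .
\]
Then $N_L = 0$. Suppose that $r < L$ and $N_{r+1} \leq \frac13$. Expand
$1/Y^{(r+1)}$ as a geometric series in $1 - Y^{(r+1)}$. From
(\ref{contour_recursion}), (\ref{diagonal}) and Lemma \ref{integrand_lemma} we
obtain
\[
 N_r \leq 8L\epsilon\, \frac{1 + N_{r+1}}{1 - N_{r+1}}
 \leq \frac16 \cdot 2 = \frac13.
\]
By downward induction $N_0 \leq \frac13$. The added box has content
$|\xi| < \varrho_1$, so Lemma \ref{agreement_lemma} with $r = 0$ gives
$\|Y(\lambda,\xi) - 1\| \leq N_0$. The bound for the reciprocal follows from the
geometric series.
\end{proof}

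\section{Proof of Proposition \ref{schur_prop}}\label{schur_section}

Theorem \ref{quotient_theorem} controls only $L$ Taylor coefficients, whereas the
degree of $Z_\lambda$ can be of order $L^2$. This is enough, because $Z_\lambda$
is the determinant of a matrix whose entries, and those of its inverse, have size
$e^{O(L)}$.

Let $L = w(\lambda) + 1$. Make the substitution (\ref{substitution}) and
specialize
\[
 p_k = L^k t_k = L\,\tau_k (v/48)^{k-1}, \qquad k \geq 1.
\]
Then $s_\kappa = L^{|\kappa|} Z_\kappa/H_\kappa$ for every partition $\kappa$. In
particular $s_\kappa > 0$ at $v = 0$. Let
\[
 J(v) = (h_{\lambda_i - i + j})_{1 \leq i,j \leq L}
\]
be the Jacobi--Trudi matrix, whose determinant is $s_\lambda$. It is invertible
over $\bC[[v]]$.

\begin{lemma}\label{inverse_lemma}
Every entry of $J^{-1}$ has seminorm at most $e^{10L}$.
\end{lemma}

\begin{proof}
We begin with $v = 0$, where $h_m = L^m/m!$. Put $x_i = \lambda_i + L - i$. These
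are distinct integers in $[0,2L)$, and with $m = L - j$ we have
\[
 J(0)_{ij} = \frac{L^{x_i}}{x_i!} \cdot \frac{x_i^{\underline{m}}}{L^m}.
\]
Let $P_i$ be the polynomial of degree less than $L$ which equals $1$ at $x_i$ and
$0$ at the other nodes. Let $\Delta$ be the forward difference. Newton's formula
$P_i(y) = \sum_m \Delta^m P_i(0)\, y^{\underline{m}}/m!$ gives
\[
 (J(0)^{-1})_{ji} = \frac{L^m}{m!}\, \Delta^m P_i(0)\, \frac{x_i!}{L^{x_i}}.
\]
For $0 \leq y < L$ we have
\[
 |P_i(y)| \leq \frac{(2L)^{L-1}}{(i-1)!\,(L-i)!} \leq e^{4L}.
\]
Hence $|(J(0)^{-1})_{ji}| \leq e^L \cdot 2^L e^{4L} \cdot 4^L \leq e^{8L}$.

Now let $v$ be a variable. By the skew Jacobi--Trudi identity, the minor of $J$
obtained by deleting row $i$ and column $j$ is $s_{\kappa/(1^{j-1})}$, where
\[
 \kappa = (\lambda_1 + 1, \ldots, \lambda_{i-1} + 1, \lambda_{i+1}, \ldots,
 \lambda_L).
\]
By Pieri's rule this is the sum of $s_\eta$ over those $\eta$ for which
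$\kappa/\eta$ is a vertical strip of size $j-1$. Thus
\begin{equation}\label{inverse_entry}
 (J^{-1})_{ji} = (-1)^{i+j} \sum_\eta \frac{s_\eta}{s_\lambda}\Big|_{v=0}
 \cdot \frac{Z_\eta}{Z_\lambda}.
\end{equation}
One passes from $\lambda$ to $\eta$ by removing $\lambda_i$ boxes, adding $i-1$
boxes and removing $j-1$ boxes. This takes at most $3L$ steps, all within the
$L \times L$ square. Theorem \ref{quotient_theorem} therefore gives
$\|Z_\eta/Z_\lambda\| \leq (3/2)^{3L} \leq e^{2L}$. The weights in
(\ref{inverse_entry}) are positive and sum to $|(J(0)^{-1})_{ji}|$, so the lemma
follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{schur_prop}]
Let $Q$ be the truncation of $J^{-1}$ to degree $L$ in $v$. We have
$\sum_m h_m z^m = \exp(\sum_k p_k z^k/k)$. So the moduli of all coefficients of
all the polynomials $h_m(v)$ sum to at most
\[
 \exp\Bigl(L \sum_{k \geq 1} 48^{1-k}\Bigr) \leq e^{2L}.
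\]
By Lemma \ref{inverse_lemma}, the moduli of the coefficients of each entry of
$JQ$ sum to at most $e^{12L}$. Now $JQ - I$ consists of the terms of $JQ$ of
degree greater than $L$. For $|v| \leq e^{-13}$ its entries therefore have
modulus at most $e^{-L} < 1/L$. Hence $JQ$ is invertible, and so
$Z_\lambda \neq 0$.

The $\tau_k$ were arbitrary and $L \leq 2w(\lambda)$. Thus we may take
$C_1 = 96e^{13}$.
\end{proof}

\section{Proof of Proposition \ref{pairing_prop}}\label{pairing_section}

Write $R = R_{A,B}$, $x = \alpha\beta/n$ and
$\log R = \sum_j \gamma_j u^j$. We first bound $\gamma_j$ for $j \leq n/4$, and
then conclude with Schwarz's lemma.

Let $\phi$ be a function on types with $\phi(\emptyset) = 1$. Its
\emph{cumulants} $\phi^c$ are defined by
\[
 \phi(k_1, \ldots, k_r) = \sum_{P} \prod_{S \in P} \phi^c(k_i : i \in S),
\]
where $P$ runs over the set partitions of $\{1, \ldots, r\}$. By the exponential
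formula,
\begin{equation}\label{exponential_formula}
 \log \sum_\rho \phi(\rho) \frac{t_\rho}{z_\rho}
 = \sum_{\rho \neq \emptyset} \phi^c(\rho) \frac{t_\rho}{z_\rho}.
\end{equation}
We say that $\phi$ has \emph{size} $\theta$ if every non-empty type with
$|\rho| \leq n/2$ satisfies
\[
 |\phi^c(\rho)| \leq \frac{(\ell(\rho) - 1)!}{n^{\ell(\rho) - 1}}\,
 \theta^{j(\rho)}.
\]

\begin{lemma}\label{product_lemma}
If $\phi_1, \phi_2, \phi_3$ have sizes $\theta_1, \theta_2, \theta_3$, then their
pointwise product has size $e^3\theta_1\theta_2\theta_3$.
\end{lemma}

\begin{proof}
Let $\rho$ have $r$ parts and $|\rho| \leq n/2$. Multiply the three expansions
and group the terms by the join of the three set partitions. This shows that the
cumulant of the product is the sum of those terms for which the join has a single
block.

A block $S$ carries $(|S|-1)!$ cyclic orders. The cumulant is therefore at most
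$(\theta_1\theta_2\theta_3)^{j(\rho)}$ times
\[
 \sum n^{-|\pi_1| - |\pi_2| - |\pi_3|},
\]
where the sum is over triples of elements of $S_r$ which generate a transitive
group. Such a triple has $\sum_i |\pi_i| \geq r-1$. Since $r \leq n$, the sum is
at most
\[
 \Bigl(\frac{r}{n}\Bigr)^{r-1} \Bigl(\sum_{\pi \in S_r} r^{-|\pi|}\Bigr)^3
 = \Bigl(\frac{r}{n}\Bigr)^{r-1} \prod_{i<r} \Bigl(1 + \frac{i}{r}\Bigr)^3
 \leq \frac{(r-1)!}{n^{r-1}}\, e^{5r/2}.
\]
Finally $r \leq j(\rho)$.
\end{proof}

For $|\rho| \leq n$ define
\[
 \phi_0(\rho) = \frac{n^{|\rho|}}{n^{\underline{|\rho|}}}, \qquad
 \phi_A(\rho) = \frac{\hat\varphi_A(\rho)}{\phi_0(\rho)}, \qquad
 \phi_B(\rho) = \frac{\hat\varphi_B(\rho)}{\phi_0(\rho)}.
\]
Let all three functions vanish for $|\rho| > n$.

\begin{lemma}\label{size_lemma}
The functions $\phi_A$, $\phi_B$ and $\phi_0$ have sizes $4\alpha/n$, $4\beta/n$
and $4e^4$ respectively.
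\end{lemma}

\begin{proof}
Let $\rho$ have $r$ parts, and write $k = |\rho| \leq n/2$ and $j = j(\rho)$.
Since $Z_A = \sum_\rho \phi_A(\rho) n^{|\rho|} t_\rho/z_\rho$, formula
(\ref{exponential_formula}) and Lemma \ref{basic_lemma}b.\ give
\[
 |\phi_A^c(\rho)| \leq \frac{z_\rho\, n\alpha^j}{n^{j+r}}
 \leq \frac{2^j r!}{n^{r-1}} \Bigl(\frac{\alpha}{n}\Bigr)^j
 \leq \frac{(r-1)!}{n^{r-1}} \Bigl(\frac{4\alpha}{n}\Bigr)^j.
\]
The same argument applies to $B$.

For $\phi_0$ we use an expansion familiar from monotone factorizations
\cite{matsumoto_novak}. A \emph{configuration} on $\{1, \ldots, k\}$ assigns to
each $i$ a finite word in the letters $1, \ldots, i-1$. Its weight is $n^{-m}$,
where $m$ is the total length of the words. The total weight of all
configurations is
\[
 \prod_{i=1}^{k} \Bigl(1 - \frac{i-1}{n}\Bigr)^{-1} = \phi_0(\rho).
\]
Cut $\{1, \ldots, k\}$ into intervals of lengths $\rho_1, \ldots, \rho_r$. Join
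two intervals if a letter from one occurs in the word of a point of the other. A
configuration splits uniquely into configurations on the connected components.
Hence $\phi_0^c(\rho)$ is the total weight of the connected configurations.

A connected configuration has $m \geq r-1$. Since $2k \leq n$, we get
\[
 \phi_0^c(\rho) \leq \Bigl(\frac{2k}{n}\Bigr)^{r-1}
 \prod_{i=1}^{k} \Bigl(1 - \frac{i-1}{2k}\Bigr)^{-1}
 \leq \frac{(r-1)!}{n^{r-1}}\, e^{2k}\, 2^k.
\]
Now use $k \leq 2j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pairing_prop}]
Put $\phi = \phi_A\phi_B\phi_0$. By the two lemmas, $\phi$ has size $64e^7x/n$.
Moreover
\[
 R(u) = \sum_\rho \phi(\rho)\, \frac{n^{|\rho|} u^{j(\rho)}}{z_\rho}.
\]
Let $j \leq n/4$. A type with $j(\rho) = j$ has $|\rho| \leq n/2$, so
(\ref{exponential_formula}) gives
\[
 |\gamma_j| \leq n (64e^7x)^j \sum_{j(\rho) = j}
 \frac{(\ell(\rho)-1)!}{z_\rho} \leq n(128e^7x)^j.
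\]
Here we bounded the last sum by the number of compositions of $j$.

Set $K_0 = 256e^7$ and $P(u) = \sum_{j \leq n/4} \gamma_j u^j$. On the disc
$|u| \leq 1/(K_0x)$ we then have $|P(u)| \leq n$. On the same disc, Lemma
\ref{basic_lemma}c.\ gives
\[
 |R(u)| \leq \sum_{\sigma \in S_n}
 \Bigl(\frac{16e^6 x|u|}{n}\Bigr)^{|\sigma|}
 \leq \prod_{i<n} \Bigl(1 + \frac{i}{n}\Bigr) \leq e^n.
\]
The entire function $Re^{-P} - 1$ is thus bounded by $e^{2n} + 1 < e^{3n}$ on the
disc. It vanishes at the origin to order greater than $n/4$. By Schwarz's lemma
its modulus is less than $1$ for $|u| \leq e^{-12}/(K_0x)$. Hence $R$ has no zero
there, and we may take $C_2 = 256e^{19}$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{main_theorem} part b.}

We use two classical obstructions. For odd $b$ the involution $\omega$ gives
\begin{equation}\label{omega_rule}
 p(\lambda;\mu,\nu) = p(\lambda';\mu',\nu'),
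\end{equation}
see \cite[I.8, Example 1]{macdonald}. So we may assume that
$w(\mu) = \ell(\mu)$. Put $q = w(\nu) \geq 2$ and
$W = q\,w(\mu)^{1/b} \leq \sqrt{n}$. We must find $\lambda$ with
$w(\lambda) \leq 24n/W$ and vanishing coefficient.

Suppose first that $W \geq 12q$. Let $d = \lfloor W/6 \rfloor$, so that
$d \geq q$ and $d \geq W/12$. Since $\nu$ is a rectangle,
$H_\nu \geq (q!)^{b/q} \geq (q/e)^b$. The hook-content formula gives
\[
 \dim S_\nu(\bC^d) \leq \Bigl(\frac{2ed}{q}\Bigr)^b < \ell(\mu).
\]
Hence $S_\mu(S_\nu \bC^d) = 0$, and the coefficient vanishes for every $\lambda$
with at most $d$ rows. Take $\lambda$ with $d$ rows, as nearly equal as possible.
As $d \leq \sqrt{n}$, its width is $\lceil n/d \rceil \leq 24n/W$.

Suppose next that $W < 12q$, and that the rows of $\nu$ have length $q$. Every
constituent of $s_\mu[s_\nu]$ occurs in $s_\nu^a$, and so has at most $n/q$ rows.
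Take $\lambda$ with $n/q + 1$ rows, as nearly equal as possible. These rows have
length at most $q \leq n/q$, so $w(\lambda) \leq 2n/q \leq 24n/W$. If instead the
columns of $\nu$ have length $q$, the same argument applies with rows and columns
exchanged. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{foulkes_corollary}]
For $\mu = (a)$ and $\nu = (b)$ we have $x = w(\lambda)/a^{1-1/b}$. This gives
the first statement.

By the theorem of Erd\H{o}s and Lehner \cite{erdos_lehner}, almost all partitions
of $n$ have both $\lambda_1$ and $\lambda_1'$ asymptotic to
$\frac{\sqrt6}{2\pi}\sqrt{n}\log n$. If $3 \leq b \leq \log n$ then
$a^{1-1/b} \geq (n/\log n)^{2/3}$. If $b \geq \log n$ then $a^{1-1/b} \geq a/e$.
So almost all $\lambda$ occur when $3 \leq b \leq \delta\sqrt{n}/\log n$, after
decreasing $\delta$. On the other hand every constituent has at most $a$ rows,
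and $\frac13 < \frac{\sqrt6}{2\pi}$. So almost none occur when
$b \geq 3\sqrt{n}/\log n$.

Now let $\lambda$ be a square and fix $b \geq 5$. Then $x = O(n^{1/b - 1/2})$.
The character $\chi^\lambda$ vanishes on odd permutations, so $R$ is even. Hence
\[
 \sum_j \gamma_j = \gamma_2 + O(n^{4/b - 1}).
\]
Let $K_2$, $K_3$ and $K_{2,2}$ be the scalars by which the class sums of
transpositions, $3$-cycles and double transpositions act on $V_\lambda$. The
classical identities
\[
 K_2 = \sum_\square c(\square), \qquad
 K_3 = \sum_\square c(\square)^2 - \binom{n}{2}, \qquad
 K_2^2 = \binom{n}{2} + 3K_3 + 2K_{2,2}
\]
apply with $\sum c(\square) = 0$ and $\sum c(\square)^2 = n(n-1)/6$. They show
that the character ratio is $-1/(n-2)$ at a $3$-cycle, and $2/((n-2)(n-3))$ at a
double transposition. The group $G$ contains $n(b-1)(b-2)/3$ permutations of the
first kind, and $n^2(b-1)^2/8 + O(n)$ of the second. Thus
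\[
 \gamma_2 \to -\frac{(b-1)(b-2)}{3} + \frac{(b-1)^2}{4}
 = -\frac{(b-1)(b-5)}{12}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{invariant_corollary}]
Let $ab = dm$. The space of invariants of degree $a$ has dimension
$\langle h_a[h_b], s_{(m^d)}\rangle$. By Corollary \ref{foulkes_corollary}, with
$\delta \leq 1$, it is non-zero when $d$ and $m$ are at most $\delta a^{1-1/b}$.
This condition reads
\[
 a_0 := (d/\delta)^{b/(b-1)} \leq a \leq (\delta d/b)^b =: a_1.
\]
Write $d = yb$, where $y \geq K \geq 2/\delta$. Then
$a_0 \leq (yb/\delta)^{3/2}$, while
\[
 a_1 \geq (\delta y)^3\, 2^{b-3} \geq (\delta y)^3\, b^{3/2}/6.
\]
So $a_1 \geq 4a_0$ if $K$ is large.

The degrees $a$ with $d \mid ab$ are the multiples of an integer not exceeding
$d$, and $d \leq a_0$. Let $a_*$ be the least such degree which is at least
$a_0$, so that $a_* \leq 2a_0$. Every larger such degree is the sum of a multiple
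of $a_*$ and one such degree in $[a_*, 2a_*) \subset [a_0, a_1]$. A product of
non-zero invariants is non-zero, and $a_0 \leq \delta^{-3/2} d^{b/(b-1)}$. This
proves the first statement.

Now let $b$ be odd. By (\ref{omega_rule}), an invariant of degree $a$ forces
$\Lambda^a(\Lambda^b \bC^m) \neq 0$. Hence
$a \leq \binom{m}{b} \leq (ea/d)^b$, which is the second statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thrall_corollary}]
We have $\Lie_i = \frac1i \sum_{k \mid i} \pm p_k^{i/k}$, where $k$ runs over
squarefree divisors and the signs are given by the M\"obius function. Thus
$i!/d(\Lie_i) = i$. On $\cD(4)$, the polynomial $Z_{\Lie_i} - 1$ is a sum of
fewer than $i$ terms, each of modulus at most $2^{-i}$. So $\Lie_i$ is
$4$-admissible.

By Proposition \ref{schur_prop} and Lemma \ref{plethysm_lemma}, $h_m[\Lie_i]$ is
$12C_1 m^{1/i}$-admissible for $m \geq 1$. Hence $L_\rho$ is
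$12C_1 \max_i m_i^{1/i}$-admissible, and $d(L_\rho) = n!/z_\rho$. Proposition
\ref{pairing_prop} shows that $R_{s_\lambda, L_\rho}(u) = \prod_i (1-\zeta_i u)$
with fewer than $n$ factors and all $|\zeta_i| = O(y/n)$. For small $\delta$ its
value at $u = 1$ is therefore $e^{O(y)}$, and (\ref{pairing}) completes the
proof.
\end{proof}

\end{document}
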